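# Nilpotent components of the variety of Lie algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** The variety of $n$-dimensional complex nilpotent Lie algebras is shown to have $\exp(n^{5/2+o(1)})$ irreducible components. The lower bound is obtained in a stronger form: the variety of *all* $n$-dimensional Lie algebras has at least $\exp(cn^{5/2})$ components which contain only nilpotent algebras of class at most three. The proof associates with every unital associative algebra an open set of Lie brackets, from whose graded contractions the algebra may be recovered up to a small deformation. It also gives three-step nilpotent Lie algebras which are not contractions of any other algebra. Class three is optimal in both statements.

## 1. Introduction

The Lie brackets on $\mathbb C^n$ form an affine variety $\mathcal L_n$, and the contractions (or degenerations) of a Lie algebra are the points in the closure of its $GL_n$-orbit. Since a classification is out of reach for large $n$, it is natural to ask how many irreducible families are needed to describe all Lie algebras. The same question arises for the closed subvarieties
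$$\mathcal L_n\supset\mathcal R_n\supset\mathcal N_n\supset\mathcal N_{n,k}$$
of solvable algebras, nilpotent algebras, and nilpotent algebras of class at most $k$.

The problem for $\mathcal N_n$ goes back to Vergne [1], who showed that this variety is reducible for large $n$. The lower bounds known to us come from filiform algebras and are linear in $n$ (see [2]). For $\mathcal L_n$, studied in [3–5], the number of components grows at least as $\exp(c\sqrt n)$, but the components used to show this are not nilpotent. In the other direction, Bézout's inequality gives $\exp(O(n^3))$.

A related question, raised by Grunewald and O'Halloran [6], is whether every nilpotent algebra of dimension greater than one is a proper contraction. This holds if the algebra has a nonzero semisimple derivation [7]. Fernández Ouaridi and Omirov [8] have recently found counterexamples, all of the maximal class $n-1$.

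We shall prove the following result. *There are constants $c,C>0$ such that, for all sufficiently large $n$,*

*a) at least $\exp(cn^{5/2})$ irreducible components of $\mathcal L_n$ are contained in $\mathcal N_{n,3}$;*

*b) each of $\mathcal L_n,\mathcal R_n,\mathcal N_n,\mathcal N_{n,k}$ has at most $\exp(Cn^{5/2}\log n)$ irreducible components.*

The components in a) are also components of every intermediate variety. Hence
$$\#\{\text{components of }\mathcal X\}=\exp\big(n^{5/2+o(1)}\big),\qquad \mathcal X=\mathcal L_n,\ \mathcal R_n,\ \mathcal N_n,\ \mathcal N_{n,k}\ (k\ge3).\tag{1.1}$$

Part a) occupies Secs. 2–5. Isolating a component by controlling the deformations of negative degree is a method familiar from Hilbert schemes [9,10]. Here such deformations do exist, and we shall obstruct them by means of a deformation of positive degree. The count itself rests on the transversality theorem of Mukhin, Tarasov and Varchenko [11].

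Part b), proved in Sec. 6, follows Sims' idea [12] (see also [5]) of describing an algebra through a subalgebra with few generators. The exponent $5/2$ already occurs in the Newman–Seeley error term for the number of $p$-groups (see [13]). Two facts on modules needed in Sec. 2 are proved in Appendix A.

## 2. The graded algebra $\mathfrak n(A)$ and its second cohomology

Let $A$ be a finite-dimensional unital associative algebra. Take two disjoint copies $G',G''$ of $(\mathbb Z/5)^3$, with standard generators $\epsilon_1,\epsilon_2,\epsilon_3$, and an integer $p_g\ge11$ for each $g\in G'\sqcup G''$. A *vertex* is a pair $u=(g,i)$ with $1\le i\le p_g$; we call $g$ its *position* and $i$ its *label*. The second copy serves only to adjust the dimension, and on it $A$ is always to be read as $\mathbb C$.

A pair $(u,v)$ is *admissible*, of degree $|S|$, if both positions lie in the same copy and
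$$\operatorname{pos}v-\operatorname{pos}u=\sum_{i\in S}\epsilon_i,\qquad S\subset\{1,2,3\}.$$
Let $E$ be the direct sum of copies $e_{uv}(A)$ of $A$, one for each admissible pair, with product
$$e_{uv}(a)\,e_{v't}(a')=\delta_{vv'}\,e_{ut}(aa').\tag{2.1}$$
The right-hand side is zero when $(u,t)$ is not admissible. Then $E=E_0\oplus E_1\oplus E_2\oplus E_3$ is a graded associative algebra. We define $\mathfrak n=\mathfrak n(A)$ to be $E_1\oplus E_2\oplus E_3$ with the commutator bracket $\mu$.

An element of a single $e_{uv}(A)$ has *source* $u$, *target* $v$ and *weight* $[u]-[v]$ in the free abelian group on the vertices. If its degree is one we call it a *generator*. A *block* is the sum of the spaces $e_{uv}(A)$ with prescribed positions of $u$ and $v$.

Cochains inherit a degree and a weight, namely those of the value minus those of the arguments. The two-cocycle condition and the coboundaries are
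$$\nu([x,y],z)+[\nu(x,y),z]=\nu(x,[y,z])+[x,\nu(y,z)]+\nu([x,z],y)+[\nu(x,z),y],\tag{2.2}$$
$$\delta\phi(x,y)=[\phi x,y]+[x,\phi y]-\phi[x,y].\tag{2.3}$$

Let $\mathfrak d$ be the space of derivations of the associative algebra $\mathfrak n$ which preserve every block. A linear map $D:E_1\to\mathfrak d$, extended by zero on $E_2\oplus E_3$, gives a cocycle of degree $-1$,
$$\nu_D(x,y)=D_xy-D_yx.\tag{2.4}$$
We call a cocycle *standard* if it is the sum of a coboundary and some $\nu_D$. Eq. (2.3) also makes sense for a map $\phi:\mathfrak n\to E$ of degree $-1$, and then gives a standard cocycle, because $\operatorname{ad}E_0\subset\mathfrak d$.

We now show that *$H^2(\mathfrak n,\mathfrak n)$ vanishes in degrees $\le-2$, is represented by the cocycles (2.4) in degree $-1$, and has weight zero in degree $0$.*

### Reduction to generators

Let us first check that a cocycle $\nu$ vanishing on $E_1\times E_1$ is a coboundary. Let $j\ge3$ be the lowest total degree of a pair of arguments on which $\nu\neq0$. On triples of total degree $j$, (2.2) becomes
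$$\nu([x,y],z)=\nu(x,[y,z])+\nu([x,z],y).\tag{2.5}$$

Consider weight vectors $x,y$ of total degree $j$. Suppose that neither has as target the source of the other. One of them, say $x$, has degree at least two. It is then the bracket of two elements commuting with $y$: it suffices to factor $x$ through a vertex not occurring in $y$. Thus $\nu(x,y)=0$.

For the remaining pairs, take a chain $X_1,\dots,X_j$ of consecutive generators leading from $u$ to $t$. By (2.5),
$$\nu(X_1\cdots X_k,\ X_{k+1}\cdots X_j)$$
does not depend on the cut $k$. Since $j\ge3$, the cut may be placed away from any given interior vertex. We may therefore change the label of that vertex, exchange the two adjacent directions, or move a coefficient across it, without changing the value.

The value thus depends only on $u$, $t$ and the product of the coefficients. It vanishes if a direction is repeated, for we may then arrange $X_1X_2=0$. Hence $\nu(x,y)=\psi[x,y]$ in total degree $j$, with $\psi$ a linear map on $E_j$ (zero if $j>3$). Adding $\delta\psi$ raises $j$, and the assertion follows by induction.

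Now let $\nu$ be homogeneous of degree $d\le0$ and weight $w$, with $(d,w)\ne(0,0)$. We have to prove that it is standard. It vanishes automatically on $E_1\times E_1$ unless $d\in\{-1,0\}$, $w\ne0$, and $w$ involves at most six vertices. We assume these conditions from now on.

Let $F$ be the set of labels among $1,\dots,11$ which do not occur in $w$, so that $|F|\ge5$. For nonempty $L\subset F$, let $E^L$ and $\mathfrak n^L$ be the subalgebras on the vertices with labels in $L$. For a vertex $v$ with label outside $L$, consider the left $E^L$-module
$$Q^L_v=\bigoplus_{\operatorname{label}(s)\in L}e_{sv}(A).$$
A subscript $+$ will denote the part of positive degree. We simplify $\nu$ in four steps, always subtracting standard cocycles of degree $d$ and weight $w$.

### a) The derivation part

Every weight of $\mathfrak n$ has the form $[u]-[v]$, so $\nu(\mathfrak n^F,\mathfrak n^F)=0$. If $Y$ is a generator of weight $-w$, then (2.2) shows that $D_Y=\nu(Y,\cdot)$ is a derivation of $\mathfrak n^F$ preserving each $e_{uv}(A)$. It is therefore a derivation of the associative product.

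We extend $D_Y$ to an element of $\mathfrak d$ by fixing a retraction of the set of all labels onto $F$, and letting $D_Y$ act on $e_{uv}(A)$ as it does for the retracted pair. Set $D=0$ on all other weight spaces. After subtracting $\nu_D$ we have
$$\nu(\mathfrak n^F,Y)=0\qquad\text{for generators $Y$ of weight }-w.\tag{2.6}$$

### b) The action of $\mathfrak n^F$

Let $b\in\mathfrak n^F$ and $z\in(Q_v^F)_+$ be weight vectors. By weight, $\nu(b,z)$ can be nonzero only if the target of $b$ is the source of $z$ and $w=[v]-[v']$ for some $v'$. The value then lies in $Q^F_{v'}$ and has the source of $b$. Together with (2.2), this gives
$$\nu(b'b,z)=\nu(b',bz)+b'\nu(b,z)\qquad(b,b'\in\mathfrak n^F).$$

By (A.2) of the Appendix, $\nu(b,z)=b\phi(z)-\phi(bz)$ for a linear map $\phi:(Q_v^F)_+\to Q_{v'}^F$. We take its component of degree $d$ and weight $w$, extend it by zero and subtract $\delta\phi$. This preserves a), and yields
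$$\nu(\mathfrak n^F,z)=0\qquad\text{whenever the source of $z$ has label in }F.\tag{2.7}$$

### c) The action of an arbitrary generator

Let $Y\in e_{ut}(A)$ be a generator, and let $L=L(Y)$ be $F$ with the labels of $u$ and $t$ removed. By weight and (2.6), $\nu(\mathfrak n^L,Y)=0$. For $b\in\mathfrak n^L$ and $z\in(Q_v^L)_+$, eqs. (2.2) and (2.7) therefore give
$$\nu(bz,Y)=b\,\nu(z,Y).$$

Here $\nu(z,Y)$ lies in $Q^L_{v'}$, where $[v]-[v']=[u]-[t]+w$; it is zero if there is no such $v'$. By (A.1), $\nu(z,Y)=z\phi_v(Y)$ for a unique $\phi_v(Y)\in e_{vv'}(A)$ of degree $1+d$. Define a linear map by $\phi(Y)=\sum_v\phi_v(Y)$ on generators and $\phi=0$ on $E_2\oplus E_3$.

If the label of $u$ is in $F$, then necessarily $v=u$. In that case $z\in\mathfrak n^F$, and $\phi(Y)=0$ by (2.7). Thus $\phi$ kills every element whose source has label in $F$. Consequently $\delta\phi(z,Y)=z\phi(Y)$ when the source of $z$ has label in $L(Y)$. Subtracting $\delta\phi$ we obtain, for all generators $Y$,
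$$\nu(z,Y)=0\qquad\text{whenever the source of $z$ has label in }L(Y).\tag{2.8}$$

### d) The quadratic relations

The kernel of the bracket $\Lambda^2E_1\to E_2$ is spanned by the products $X\wedge Y$ of commuting generators and the elements
$$e_{uv}(a)\wedge e_{vt}(a')-e_{uv'}(aa')\wedge e_{v't}(1).$$
Let $\sum X\wedge Y$ be one of these. It involves at most four vertices, so some label $\ell\in F$ does not occur in it. Moreover, $\sum\nu(X,Y)$ is a weight vector $e_{u't'}(a'')$ of degree at most two.

Choose a generator $Z=e_{su'}(1)$ such that $s$ has label $\ell$ and $(s,t')$ is admissible. Sum (2.2) over the triples $(Z,X,Y)$. By (2.8) and $\sum[X,Y]=0$, all that remains is
$$0=\Big[Z,\sum\nu(X,Y)\Big]=e_{st'}(a'').$$
Hence $\nu$ factors through the bracket on $\Lambda^2E_1$. After a further coboundary it vanishes there, and the reduction to generators completes the proof.

## 3. A deformation of $\mathfrak n(A)$ with a nilpotent neighbourhood

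The cocycles (2.4) include directions which lead out of $\mathcal N_n$. We now construct a cochain $\omega$ of degree $+1$ which obstructs all of them.

Let us call the blocks of $E_1$ *edges*. On each edge $f$ there are nonzero alternating forms $b^f_1,\dots,b^f_{14}$ such that only scalar operators preserve all their kernels. To see this, write $f$ as $U\oplus U$ or $U\oplus U\oplus\mathbb Cy$. Take the two copies of $U$, the graph of the identity, and the graphs of two generators of $\operatorname{End}U$. In the second case add the lines through $y$ and $y+(u,0)$, with $u\ne0$. Only scalars preserve these subspaces. Each of them is an intersection of at most two subspaces of positive even codimension, and the latter are kernels of nonzero alternating forms.

Choose nonzero vectors $z_{kl}$, $1\le k\le14$, $1\le l\le7$, in $98$ different blocks of $E_3$. Put
$$\omega(Y,Z)=\sum_{k,l}b_k^f(Y,Z)\,z_{kl}\qquad(Y,Z\text{ in the same edge }f),\tag{3.1}$$
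and $\omega=0$ on all other pairs of blocks.

Write $\operatorname{Jac}\lambda=\sum_{\rm cycl}\lambda(x,\lambda(y,z))$, and let $\{\lambda,\lambda'\}$ be the cross term in $\operatorname{Jac}(\lambda+\lambda')$. Given a three-cochain, let $\Pi$ denote its part of degree zero, restricted and projected as follows. The arguments are $X\in e$ and $Y,Z\in f$, where $e,f$ are distinct edges, neither of which ends where the other starts. The value is taken modulo the blocks of $E_3$ which start where $e$ or $f$ starts, or end where $e$ or $f$ ends. At most four blocks are discarded in this way.

These arguments commute, so $\Pi$ kills coboundaries. The bracket $\{\,,\}$ descends to cohomology [14], and hence $\Pi\{\nu,\nu'\}$ depends only on the classes of the cocycles $\nu,\nu'$. Also, no cancellation occurs in the sum of the weights of $X,Y,Z$. Therefore *all weights in the target of $\Pi$ are nonzero*.

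Let us check that
$$\Pi\{\nu_D,\omega\}=0\quad\Longrightarrow\quad D=0.\tag{3.2}$$
On the triples considered,
$$\{\nu_D,\omega\}(X,Y,Z)=D_X\omega(Y,Z)-\omega(D_XY,Z)-\omega(Y,D_XZ).$$
Fix $X\in e$. For each $z_{kl}$ which is not discarded we get
$$b^f_k(Y,Z)\,D_Xz_{kl}=\big(b_k^f(D_XY,Z)+b_k^f(Y,D_XZ)\big)z_{kl}.$$
Thus $D_X$ preserves the kernel of every $b_k^f$. It acts on $f$ as a scalar $\lambda_f$, and on these $z_{kl}$ as $2\lambda_f$. Three edges discard at most six blocks, so all the $\lambda_f$ have a common value $\lambda$.

The derivation $D_X-\lambda\deg$ therefore vanishes on all edges, except possibly $e$ and the six edges immediately preceding or following it. Now an element of $\mathfrak d$ which vanishes on three sides of a square vanishes on the block of their products, and hence on the fourth side. Each of the six edges lies in a square whose other sides are not exceptional: use a direction different from its own and from that of $e$. The same argument then applies to $e$. Thus $D_X=\lambda\deg$. Evaluation on a retained $z_{kl}$ gives $3\lambda=2\lambda$, which proves (3.2).

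We now use the local description of $\mathcal L_n$, $n=\dim\mathfrak n$, due to Nijenhuis and Richardson [14]. Neighbourhoods will refer to the classical topology. Decompose the two-cochains, compatibly with degree and weight, as
$$C^2=B^2\oplus H\oplus W,\qquad Z^2=B^2\oplus H.$$
There are no two-cochains of degree greater than one. By Sec. 2, $H=H_{-1}\oplus H_0\oplus H_1$, and $H_0$ has weight zero.

For reasons of degree, $\mu+\nu$ is a Lie bracket for every cochain $\nu$ of degree one. In particular $\omega$ is a cocycle, and we replace it by its representative in $H_1$. By (3.2), the map $\Pi\{\cdot,\omega\}$ is injective on $H_{-1}$.

For $h\in H$ and $x\in W$, project the equation $\operatorname{Jac}(\mu+h+x)=0$ onto $B^3$, again compatibly with the gradings. The implicit function theorem gives a unique small solution $x(h)=O(|h|^2)$. Its power series respects degree and weight. Every Lie bracket in $\mu+H+W$ close to $\mu$ has the form $\mu(h)=\mu+h+x(h)$.

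The series $\Pi\operatorname{Jac}\mu(h)$ takes values of degree zero and nonzero weight. Each of its monomials must therefore contain both a coordinate of $h_{-1}$ and a coordinate of $h_1$. Its quadratic part is $\Pi\{h_{-1},h_1\}$, so
$$\Pi\operatorname{Jac}\mu(h)=\Pi\{h_{-1},h_1\}+O\big(|h|\,|h_{-1}|\,|h_1|\big).\tag{3.3}$$
For $h_1$ in a small cone around $\omega$, the first term has norm at least a positive constant times $|h_{-1}||h_1|$. Fix a sufficiently small $t\ne0$. If $h$ is near $t\omega$ and $\mu(h)$ is a Lie bracket, (3.3) forces $h_{-1}=0$.

The action map $GL_n\times(\mu+H+W)\to C^2$ is a submersion near $(1,\mu)$. We conclude that *every Lie bracket close enough to $\mu+t\omega$ is isomorphic to one of the form*
$$\mu_0+\mu_1,\tag{3.4}$$
*where $\mu_1$ has degree one and $\mu_0$ has degree and weight zero. By shrinking the neighbourhood, $\mu_0$ may be made as close to $\mu$ as desired.*

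The brackets (3.4) are nilpotent of class at most three. Since $E_1$ still generates, $\mu_0$ is the contraction of (3.4) along its lower central series.

## 4. Schubert problems and the coefficient algebras $A_\alpha$

We next construct many associative algebras which can be told apart even after a small deformation.

Let $V$ be the space of polynomials in $x$ of degree less than $82k$. For $s=1,\dots,80$, let $F_s\subset V$ consist of the multiples of $(x-s)^{3k}$. Consider
$$\mathcal S=\{W\subset V:\ \dim W=2k,\ \ \dim(W\cap F_s)\ge k\ \text{ for all }s\}.\tag{4.1}$$
Each condition defines a Schubert variety with partition $((2k)^k)$, and the codimensions add up to the dimension $160k^2$ of the Grassmannian.

By [11], Schubert varieties for the flags of vanishing orders at distinct real points meet transversally when their codimensions add up to that dimension. Thus $\mathcal S$ is finite. Its cardinality is the intersection number, which is the dimension of the $SL_{2k}$-invariants in $R^{\otimes80}$, where $R$ has highest weight $((2k)^k)$.

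Since $R$ is self-dual, $|\mathcal S|$ is at least the largest multiplicity in $R^{\otimes40}$. Weyl's formula gives $\dim R\ge2^{k^2}$. Put $b=\binom{82k}{2k}<2^{14k}$. The highest weights in $R^{\otimes40}$ fit in a $2k\times80k$ rectangle, so there are at most $b$ of them. By Weyl's formula, each gives a representation of dimension at most $b^{2k-1}$. Hence
$$|\mathcal S|\ge2^{40k^2}/b^{2k}\ge2^{12k^2}.\tag{4.2}$$

To keep the $F_s$ fixed under deformation we use the operators $\partial=d/dx$ and $\theta_s=(x-s)\partial$, $0\le s\le80$. They satisfy
$$\partial\theta_0=\theta_0\partial+\partial,\qquad \theta_{s-1}=\theta_s+\partial,\qquad\theta_sF_s\subset F_s\quad(s\ge1).\tag{4.3}$$
These relations may be expressed by incidences, as in the classical construction of von Staudt and von Neumann [15]. In $V^3=V_1\oplus V_2\oplus V_3$, let $\Gamma_{ij}(a)$ be the graph of $-a:V_i\to V_j$, and regard $F_s$ as a subspace of $V_1$. Then
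$$\begin{aligned}
\Gamma_{13}(a'a)&=\big(\Gamma_{12}(a)+\Gamma_{23}(a')\big)\cap(V_1+V_3),\\
\Gamma_{13}(a+a')&=\Big(\big((\Gamma_{13}(a)+V_2)\cap(\Gamma_{12}(1)+V_3)\big)+\Gamma_{23}(a')\Big)\cap(V_1+V_3),\\
aF_s\ (\text{in }V_2)&=\big(\Gamma_{12}(a)+F_s\big)\cap V_2.
\end{aligned}\tag{4.4}$$
Let $\mathcal P$ consist of $V^3$ and all subspaces occurring in (4.4), intermediate ones included, for $a,a'$ among $1,\partial,\theta_s,\partial\theta_0,\theta_0\partial$. Its cardinality is bounded independently of $k$.

Consider a nearby family of subspaces with the same inclusions. By semicontinuity of dimension, it satisfies the same identities of sum and intersection. A change of coordinates close to the identity restores $V_1,V_2,V_3,\Gamma_{12}(1)$ and $\Gamma_{23}(1)$. By (4.4), the family then defines operators $\partial',\theta'_s$ and subspaces $F'_s$ which satisfy (4.3).

The operator $\theta_0'$ has simple spectrum, and $\partial'$ lowers its eigenvalues by one. Applying powers of $\partial'$ to the eigenvector near $x^{82k-1}$ gives a basis. After another small change of coordinates we thus have
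$$\partial'=\partial,\qquad\theta'_s=\theta_s+\text{const},\qquad F'_s=F_s.\tag{4.5}$$
The last equality holds because $\theta_s$ has finitely many invariant subspaces. Only scalars commute with both $\partial$ and $\theta_0$, so the identification with $V$ in (4.5) is unique up to a scalar.

Put $r=\lfloor\sqrt k\rfloor$. Take the quiver of inclusions of $\mathcal P$, with its commutativity relations. Add new nodes and arrows
$$P_{sj}\xrightarrow{\ \pi_{sj}\ }B_s\xrightarrow{\ g_{si}\ }F_s,\qquad V_1\xrightarrow{\ q_i\ }B\xrightarrow{\ \tau_j\ }K_j\qquad(1\le i,j\le r).$$
Denoting by $\iota_s$ the inclusion $F_s\to V_1$, impose
$$q_i\iota_sg_{si}=0,\qquad g_{si}\pi_{sj}=0\ \ (i\ne j),\qquad\tau_jq_i=0\ \ (i\ne j).\tag{4.6}$$
The resulting algebra $\mathcal C$ has dimension $O(r^2)$.

For $\alpha=(W_1,\dots,W_r)\in\mathcal S^r$ we choose a $\mathcal C$-module $M_\alpha$ as follows. On $\mathcal P$ it consists of the subspaces themselves. At $B_s$ it is $\mathbb C^k$, embedded by $g_{si}$ in $W_i\cap F_s$. At $B$ it is $\mathbb C^{80k}$, with $\ker q_i=W_i$. At the remaining nodes it is zero. We define
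$$A_\alpha=\begin{pmatrix}\mathcal C&M_\alpha\\0&\mathbb C\end{pmatrix}\times\mathbb C\times\cdots\times\mathbb C.\tag{4.7}$$
The first factor has dimension $O(k)$, independent of $\alpha$. Hence $\dim A_\alpha$ can be made equal to any large integer $m$, with $k$ at least a constant times $m$. By (4.2), there are then at least $\exp(c'm^{5/2})$ tuples $\alpha$, for a constant $c'>0$.

Let $A'$ be a unital associative law close to $A_\alpha$. A complete system of orthogonal idempotents persists under small deformations (see [16]). We may thus assume that $A'$ has the same Peirce spaces, with slightly perturbed products. The images in the space at $V^3$ of the spaces at the nodes of $\mathcal P$ form a nearby family with the same inclusions. Hence (4.5) applies.

Composition with the $\pi_{sj}$ gives a basis of linear forms on $\operatorname{Hom}(B_s,F_s)$, and composition with the $\tau_j$ gives one on $\operatorname{Hom}(V_1,B)$. Let $g'_{si}$ and $q'_i$ be the dual bases. They satisfy the last two relations in (4.6). The map
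$$\operatorname{Hom}(B_s,B)\to\bigoplus_{j\ne l}\operatorname{Hom}(P_{sl},K_j),\qquad y\mapsto(\tau_jy\pi_{sl}),$$
is injective for $A_\alpha$, and so for $A'$. It kills $q'_i\iota_sg'_{si}$, so the first relation persists as well.

Under the identification (4.5), the kernel of $q'_i$ is therefore an element of $\mathcal S$ close to $W_i$. As $\mathcal S$ is finite, it equals $W_i$.

Let us say that an algebra has *type* $\alpha$ if this procedure can be carried out and gives $\alpha$, for some assignment of a complete system of primitive orthogonal idempotents to the nodes and factors of (4.7). Once the assignment is fixed, the only choices are scalars, which do not affect the result. Such systems are conjugate up to order. We have shown that *all laws near $A_\alpha$ have type $\alpha$, and an algebra of dimension $m$ has at most $m!$ types.* By Chevalley's theorem, having type $\alpha$ is a constructible condition.

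## 5. Graded contractions and the number of nilpotent components

Let us first recover an associative algebra from the contracted bracket $\mu_0$ in (3.4). The argument is a version of Malcev's reconstruction of a ring from a unitriangular group [17].

Fix vertices $u_0,u_1,u_2,u_3$ over $G'$, with successive displacements $\epsilon_1,\epsilon_2,\epsilon_3$. Put $T_{ij}=e_{u_iu_j}(A)$ and $x_i=e_{u_{i-1}u_i}(1)$. Having weight zero, $\mu_0$ gives products $m_{ijl}:T_{ij}\times T_{jl}\to T_{il}$ and vanishes on $T_{01}\times T_{23}$. The Jacobi identity then reads
$$m_{023}\big(m_{012}(a,b),c\big)=m_{013}\big(a,m_{123}(b,c)\big).\tag{5.1}$$

For $\mu_0$ near $\mu$, multiplication by the missing $x_i$ identifies each $T_{ij}$ with $T_{03}$. Write $1=x_1x_2x_3$. Setting in turn $c=1$, $a=1$ and $b=1$ in (5.1), we find that the four products coincide. They define a unital associative algebra $A(\mu_0)$ close to $A$.

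This algebra is isomorphic to the algebra of pairs $(\sigma,\sigma')\in\operatorname{End}(T_{01})^{\rm op}\times\operatorname{End}(T_{13})$ such that $m_{013}(\sigma a,y)=m_{013}(a,\sigma'y)$. Its isomorphism class is therefore invariant under weight-preserving isomorphisms of $\mu_0$.

We now fix the integers $p_g$. On $G'$ take $p_g=11$; this contributes $\kappa\dim A$ to $\dim\mathfrak n$, with $\kappa=7\cdot11^2\cdot5^3$. On $G''$ take $p_g=\kappa$, except at the two ends of one edge, where we take $\kappa+1$ and $\kappa+j$ with $0\le j<\kappa$. The contribution of $G''$ is bounded and is congruent to $j$ modulo $\kappa$. Thus every large $n$ occurs as $\dim\mathfrak n(A_\alpha)$, with $m=n/\kappa+O(1)$. The number of weights in $E_1$ is bounded by an absolute constant $C_1$.

Let $\mathcal X_\alpha\subset\mathcal L_n$ be the set of brackets isomorphic to some $\mu_0+\mu_1$ with the degrees and weight of (3.4), such that $E_1$ generates $\mu_0$ and $A(\mu_0)$ is defined and has type $\alpha$. This is a constructible subset of $\mathcal N_{n,3}$. By Secs. 3 and 4, it contains a nonempty classically open subset of $\mathcal L_n$.

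Choose an irreducible component $\mathcal Z_\alpha$ of $\mathcal L_n$ meeting that open set. Then $\mathcal X_\alpha\cap\mathcal Z_\alpha$ is Zariski dense in $\mathcal Z_\alpha$. It follows that $\mathcal Z_\alpha\subset\mathcal N_{n,3}$, and that $\mathcal X_\alpha$ contains a dense Zariski open subset of $\mathcal Z_\alpha$. If several $\mathcal Z_\alpha$ coincide, a single Lie algebra $\mathfrak g$ therefore belongs to all the corresponding $\mathcal X_\alpha$.

To bound their number, note that each presentation of $\mathfrak g$ as $\mu_0+\mu_1$ gives a weight grading of its contraction $\operatorname{gr}\mathfrak g$ along the lower central series. Such a grading is an action of a torus by graded automorphisms. It can be conjugated into a fixed maximal torus of the graded automorphism group. It is then determined by assigning one of at most $C_1$ weights to each vector of a fixed eigenbasis in degree one.

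Hence $\mathfrak g$ gives at most $C_1^n$ isomorphism classes of algebras $A(\mu_0)$, and belongs to at most $C_1^nm!$ of the sets $\mathcal X_\alpha$. The number of different $\mathcal Z_\alpha$ is at least
$$\frac{\exp(c'm^{5/2})}{C_1^n\,m!}\ge\exp(cn^{5/2})\tag{5.2}$$
for large $n$. This proves a).

## 6. Linearization of the Jacobi identity and the upper bound

We need one fact of multilinear algebra. *For an alternating map $\beta:V\times V\to W$ of finite-dimensional spaces, with $\dim W=w$, there are subspaces $S,K\subset V$ such that*
$$\dim S+\operatorname{codim}K=O(\sqrt w),\qquad\beta(K,K)\subset\beta(S,S).\tag{6.1}$$
Here $\beta(\cdot,\cdot)$ denotes the linear span of the values. The tangent space argument below is of the kind used to compare slice rank with geometric rank [18].

The case $w\le1$ is clear. Otherwise put $s=\lfloor\sqrt{w/2}\rfloor$, so that $w/8\le s^2\le w/2$. Let $f$ be the generic dimension of the span of the $s^2$ vectors $\beta(x_i,y_j)$, $1\le i,j\le s$. If $f=s^2$, we put generic $x_i,y_j$ in $S$ and divide $W$ by this span.

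Suppose that $f<s^2$. The triples $(x,y,\lambda)\in V^s\times V^s\times W^*$ with $(x,y)$ generic and all $\lambda\beta(x_i,y_j)=0$ form an irreducible variety of codimension $f$. Let $\rho$ be the generic rank of the form $\lambda\beta$ on this variety.

For fixed $\lambda$ of rank $\rho$, the tuples $x$ of rank $l$ modulo $\ker\lambda\beta$ have codimension $(s-l)(\rho-l)$. Each of them imposes $ls$ conditions on $y$. If $\rho\ge2s$, the total codimension would be at least $s^2>f$. Thus $\rho<2s$.

Projecting to $W^*$, we obtain a locally closed variety of codimension at most $f$ on which $\lambda\beta$ has constant rank $\rho$. Let $\lambda_0$ be a smooth point of it, and put $K_0=\ker\lambda_0\beta$. Constancy of the rank implies that every tangent vector at $\lambda_0$ annihilates $\beta(K_0,K_0)$. Hence
$$\operatorname{codim}K_0<2s,\qquad\dim\beta(K_0,K_0)\le f<w/2.$$
In this case we replace $V$ and $W$ by $K_0$ and $\beta(K_0,K_0)$.

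Either operation adds at most $\sqrt{2w}$ to $\dim S+\operatorname{codim}K$, and multiplies $w$ by at most $7/8$. Iteration proves (6.1).

Apply (6.1) to the bracket of an $n$-dimensional Lie algebra $\mathfrak g$, and enlarge $S$ by a complement of $K$. The subalgebra $\mathfrak h$ generated by $S$ satisfies
$$\mathfrak g=\mathfrak h+K,\qquad[K,K]\subset\mathfrak h.\tag{6.2}$$
Choose a basis $e_1,\dots,e_\sigma$ of $S$, where $\sigma=O(\sqrt n)$. Extend it to a basis of $\mathfrak h$ by elements
$$e_l=[e_{i(l)},e_{j(l)}],\qquad i(l)\le\sigma,\quad j(l)<l,\quad\sigma<l\le h,$$
and then to a basis of $\mathfrak g$ by elements of $K$. There are $\exp(O(n\log n))$ possible patterns $(\sigma,h,i,j)$. Let us fix one of them, together with a linear subspace $\mathcal T$ of the space of alternating products on $\mathbb C^n$.

Let $y$ consist of the matrices of $\operatorname{ad}e_1,\dots,\operatorname{ad}e_\sigma$ in the new basis, and the invertible matrix relating that basis to the standard one. These are $O(n^{5/2})$ variables. Through commutators they determine every $\operatorname{ad}e_l$, $l\le h$, as a polynomial of degree at most $n$. Let $x$ consist of the remaining structure constants, those of $[e_a,e_b]\in\mathfrak h$ for $a,b>h$.

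No term of the Jacobi identity contains two factors from $x$: an inner bracket involving $x$ lies in $\mathfrak h$, whose adjoint action depends only on $y$. After clearing denominators, antisymmetry, the Jacobi identity and membership in $\mathcal T$ thus form a system
$$M(y)\,x=v(y),\tag{6.3}$$
with coefficients of degree $O(n)$. As the pattern varies, the solution sets map onto $\mathcal L_n\cap\mathcal T$.

For each $q\le n^3$, the set where $\operatorname{rank}M=\operatorname{rank}(M|v)=q$ is open in the set where $\operatorname{rank}(M|v)\le q$. The latter is defined by minors of degree $O(n^4)$. By Bézout's inequality [19], equations of degree at most $\Delta$ in $N$ variables define a set with at most $\Delta^N$ components. Here this gives $\exp(O(n^{5/2}\log n))$.

Over each component of a rank stratum, the solutions of (6.3) form an affine bundle, which is irreducible. Therefore $\mathcal L_n\cap\mathcal T$ has at most $\exp(O(n^{5/2}\log n))$ components, uniformly in $\mathcal T$.

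Finally, the condition that a given flag consist of ideals, or be a central series, is linear in the bracket. Each of $\mathcal L_n,\mathcal R_n,\mathcal N_n,\mathcal N_{n,k}$ is thus a union of at most $2^n$ sets $GL_n\cdot(\mathcal L_n\cap\mathcal T)$; for $\mathcal R_n$ this uses Lie's theorem. Since $GL_n$ is irreducible, b) follows.

## 7. Conclusions and outlook

The varieties of nilpotent, solvable and arbitrary Lie algebras all have the growth exponent $5/2$ in (1.1), and components of class three already account for it. The class cannot be lowered. Indeed, $\mathcal N_{n,2}$ is covered by the $GL_n$-translates of the spaces $\operatorname{Hom}(\Lambda^2\mathbb C^{n-j},\mathbb C^j)$, $0\le j<n$, and so has at most $n$ components.

There is also a consequence for contractions. In any $\mathcal Z_\alpha$, take a bracket which lies on no other component of $\mathcal L_n$ and whose orbit has the largest dimension occurring in $\mathcal Z_\alpha$. A different orbit having this bracket in its closure would lie in $\mathcal Z_\alpha$ and have larger dimension, which is impossible. Thus *the generic member of each of these components is a three-step nilpotent Lie algebra which is not a proper contraction*. The failure of the Grunewald–O'Halloran conjecture, found in [8] in maximal class, therefore occurs already in class three. By [7] it cannot occur in class two, where there is always a grading.

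We have not decided whether the factor $\log n$ in b) can be removed, and we have made no attempt to optimize the constants.

## Appendix A: Two extension properties of the modules $Q^L_v$

We work over one copy of $(\mathbb Z/5)^3$ and write $E$ for $E^L$. Then $E=\operatorname{Mat}_{|L|}(A)\otimes\Lambda$. Here $\Lambda$ is the path algebra of the quiver $g\to g+\epsilon_i$, modulo the quadratic relations that different directions commute and a repeated direction gives zero.

Each $Q^L_v$ has the form $P\otimes\Lambda e$, where $P=A^{|L|}$ is the projective module of columns and $e$ is the idempotent of a position. The module $E$ is itself a direct sum of such modules. Every homomorphism $Q_v^L\to Q^L_{v'}$ is right multiplication by an element of $e_{vv'}(A)$.

Let $Q,N$ be direct sums of modules of this kind. We use three properties.

i) No nonzero element of $N$ of degree at most two is annihilated by $E_1$.

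ii) The kernel $\Omega$ of the multiplication map $\pi:E\otimes_{E_0}Q_1\to Q_+$ is generated by its part $\Omega_2$ of degree two, since $\Lambda$ is quadratic.

iii) $\operatorname{Ext}^1_E(Q/Q_+,N)=\operatorname{Ext}^1_E(Q_+,N)=0$. Indeed, pairing complementary paths shows that $\Lambda$ is a Frobenius algebra, so $\Lambda e$ is injective. For every $\Lambda$-module $U$ we then have
$$\operatorname{Ext}^1_E(P\otimes U,P\otimes\Lambda e)=\operatorname{End}(P)\otimes\operatorname{Ext}_\Lambda^1(U,\Lambda e)=0.$$

**(A.1)** *Let $\beta:Q_+\to N$ be linear of degree $0$ or $1$, with $\beta(bz)=b\beta(z)$ for $b\in E_+$. Then $\beta$ extends uniquely to an $E$-linear map $Q\to N$ of the same degree.*

For $a\in E_0$, $z\in Q_1$ and $b\in E_1$ we have $b\beta(az)=\beta(baz)=ba\beta(z)$. By i), $\beta$ is $E_0$-linear on $Q_1$. As $Q_1$ generates $Q_+$, it is $E$-linear. The extension exists by iii) and is unique by i).

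**(A.2)** *Let $\gamma:E_+\times Q_+\to N$ be bilinear of degree $d\in\{-1,0\}$, and suppose that*
$$\gamma(b'b,z)=\gamma(b',bz)+b'\gamma(b,z).$$
*Then $\gamma(b,z)=b\phi(z)-\phi(bz)$ for a linear map $\phi:Q_+\to N$.*

Fix $a\in E_0$ and $z\in Q_1$. The map $b\mapsto\gamma(ba,z)-\gamma(b,az)$ satisfies the hypothesis of (A.1), with $E$ in place of $Q$. It therefore equals $b\,\eta(a,z)$ for a unique $\eta(a,z)\in N_{1+d}$. By uniqueness $\eta$ is bilinear, and
$$\eta(aa',z)=a\eta(a',z)+\eta(a,a'z).$$
Since $Q_1$ is projective over $E_0$, we have $\eta(a,z)=a\phi_1(z)-\phi_1(az)$ for a linear map $\phi_1:Q_1\to N_{1+d}$. Extend $\phi_1$ by zero in higher degrees, and subtract $b\phi_1(z)-\phi_1(bz)$ from $\gamma$. We may then assume that $\gamma(ba,z)=\gamma(b,az)$ for $z\in Q_1$.

Now define $\Gamma:E\otimes_{E_0}Q_1\to N$ by $\Gamma(b\otimes z)=\gamma(b,z)$ for $b\in E_+$, and $\Gamma=0$ on $E_0\otimes Q_1$. The hypothesis on $\gamma$ gives
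$$\gamma(b,\pi x)=\Gamma(bx)-b\Gamma(x)\qquad(b\in E_+).\tag{A.3}$$
On $\Omega$, therefore, $\Gamma$ commutes with $E_+$. By i) it is $E_0$-linear on $\Omega_2$, and by ii) it is $E$-linear on $\Omega$. By iii), $\Gamma|_\Omega$ extends to an $E$-linear map $\Gamma'$ on $E\otimes_{E_0}Q_1$. Then $\Gamma'-\Gamma=\phi\circ\pi$ for a linear map $\phi$, and (A.3) becomes $\gamma(b,z)=b\phi(z)-\phi(bz)$.
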